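\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,booktabs,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\Xns}{X_{\mathrm{ns}}^+}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\PSL}{PSL}

\title{Points of large height on the modular curves $X_0(p)$, $X_0^*(N)$ and $\Xns(p)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Modular curves, quadratic points, effective Mordell conjecture}

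\begin{document}

\begin{abstract}
We prove that for every large prime $p$, at most one pair of conjugate quadratic points on $X_0(p)$ has height greater than $cp^2\log p$. For the curves $X_0^*(N)$, with $N$ squarefree, and $\Xns(p)$ of large level, we bound the height of all rational points but at most one by an effective polynomial in the level. We do this with a form of Vojta's method that uses quotients of the Jacobian of rank one over the Hecke algebra.
\end{abstract}

\maketitle

\section{Introduction}

Points of low degree on modular curves determine which isogenies and which Galois images of elliptic curves can occur. Almost every theorem about them that covers all large levels uses a quotient of the Jacobian of rank $0$. This is how Mazur \cite{Maz} determined $X_0(p)(\Q)$, and it is the first step in the work of Bilu, Parent and Rebolledo \cite{BPR} on $X_0^+(p^r)$ for $r>1$. For quadratic points the following is expected.

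\begin{conjecture}[Quadratic isogenies conjecture \cite{AKNOV}]\label{conj}
For all sufficiently large $N$, every quadratic point on $X_0(N)$ is a cusp or a CM point.
\end{conjecture}

The main obstacle comes from the rational points on $X_0^+(p)$. By the Birch and Swinnerton-Dyer conjecture, the Jacobian of this curve should have no quotient of rank $0$. The same holds for $X_0^*(N)$ with $N$ squarefree, the subject of Elkies' conjecture on $\Q$-curves \cite{Elk}, and for $\Xns(p)$, the remaining case of Serre's uniformity question.

Much is known for individual levels. Najman and Novak \cite{NN} completed the determination of the quadratic points on $X_0(N)$ for $N\le100$. The curves $\Xns(p)$ and $X_0^*(N)$ of small level can be studied by quadratic Chabauty \cite{BDMTV,ADK}. Less is known for infinite families. Dogra and Le Fourn \cite{DLF} showed that quadratic Chabauty applies to $X_0^+(p)$ and $\Xns(p)$. This bounds the number of rational points polynomially in $p$, but does not bound their height. Assuming Brumer's conjecture, Parent \cite{Par} proved that the quadratic points on $X_0(p)$ that do \emph{not} come from $X_0^+(p)(\Q)$ have height $O(p^5\log p)$. Vojta's proof of the Mordell conjecture \cite{Voj91}, whose sharpest explicit form known to us is due to Yu, Yuan and Zhou \cite{YYZ}, bounds heights outside an exceptional set. The bound on the size of that set grows with the genus and the rank.

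We prove polynomial height bounds with a single possible exception. Below, the height of a non-cuspidal point is the Weil height of its $j$-invariant. On an Atkin--Lehner quotient we take the maximum over the lifts to $X_0(N)$.

\begin{theorem}\label{thm:quad}
There is an absolute constant $c$ such that for every prime $p>c$, at most one pair of conjugate quadratic points on $X_0(p)$ has height greater than $cp^2\log p$. Such a pair, if it exists, lies over a rational point of $X_0^+(p)$.
\end{theorem}

\begin{theorem}\label{thm:rat}
There is an effectively computable absolute constant $c$ with the following property. Let $N>c$, and let $X$ be $X_0^*(N)$ with $N$ squarefree, or $\Xns(N)$ with $N$ prime. Then at most one point of $X(\Q)$ has height greater than $cN^{57}$.
\end{theorem}

For $p>37$, a non-CM elliptic curve over $\Q$ whose mod $p$ representation is not surjective gives a rational point on $\Xns(p)$; see \cite{Maz,BPR}. Hence we get the following.

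\begin{corollary}
For every prime $p>\max(c,37)$, at most one $j\in\Q$ of height greater than $cp^{57}$ belongs to a non-CM elliptic curve over $\Q$ whose mod $p$ representation is not surjective.
\end{corollary}

The method is not specific to modular curves. Let $X$ be a curve over a number field $K$, with Jacobian $K$-isogenous to $A\times A'$. We call $A$ an \emph{RM factor} if $\operatorname{Hom}_K(A,A')=0$ and $\End_K(A)\otimes\Q$ is a product of totally real fields of total degree $\dim A$. We say it has \emph{rank at most one} if $\rk A_0(K)\le\dim A_0$ for each of its $K$-simple factors $A_0$.

\begin{theorem}\label{thm:gen}
Let $X/K$ have genus $g$, stable Faltings height $h_F(X)$, and an RM factor of dimension $r\ge2$ and rank at most one. Then at most $4g-4$ points of $X(K)$ have N\'eron--Tate height greater than
$$c\,g^{15}\max(1,h_F(X)),$$
where $c$ is an effectively computable absolute constant. If $r>(g+1)/2$, these points form at most one orbit under $\operatorname{Aut}_K(X)$.
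\end{theorem}

These results do not prove Conjecture \ref{conj} or answer Serre's question. In Remark \ref{rem:last} we say what is left.

The idea is as follows. Over $\R$, the Hecke algebra splits the Mordell--Weil group into eigenspaces, and a point of large height spreads its height evenly among them. Many of the eigenspaces are lines, by Gross--Zagier and Kolyvagin--Logachev. So any two large rational points become correlated after applying a real Hecke operator that only changes signs. We prove an inequality of Vojta type for arbitrary endomorphisms, valid for every ratio of the two heights. It forces the two points onto a correspondence of small degree, which we then show to be the diagonal.

The auxiliary line bundle and the use of the Hurwitz formula go back to Vojta \cite{Voj89,Voj91}, and R\'emond \cite{Rem} proved very general inequalities of this type for points whose heights are far apart. Admissible metrics and Yuan's inequality were brought into Vojta's method in \cite{YYZ}. In place of Dyson's lemma we count sections, in the spirit of \cite{FW,MR}. Comparing the heights of a point in different factors is the idea behind the Manin--Demjanenko method \cite{Man}; see \cite{GFP} for a related explicit bound.

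We fix notation and state the results we quote in Section \ref{sec:notation}. In Section \ref{sec:method} we develop the method and prove Theorem \ref{thm:gen}. We apply it to modular curves in Section \ref{sec:results}.

\section{Conventions and notation}\label{sec:notation}

Implied constants in $\ll$ and $\gg$ are absolute, $h$ is the absolute logarithmic height, and $\Qbar\subset\C$. Let $Y/\Qbar$ be a smooth projective curve of genus $g\ge2$ with Jacobian $J$ and canonical class $\omega$, and put $\xi=\omega/(2g-2)$. We regard a point $x$ as the vector $x-\xi\in J(\Qbar)\otimes\R$. Let $\langle\ ,\ \rangle$ be the N\'eron--Tate pairing for twice the theta divisor. The N\'eron--Tate height of $x$ is $\|x\|^2=\langle x,x\rangle$.

The algebra $\End(J)\otimes\R$ acts on this space and on the holomorphic differentials. On both, the Rosati involution $t\mapsto t^*$ is the adjoint. We write $\|t\|$ for the operator norm and $\tr t$ for the real part of the trace, both taken on differentials.

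\subsection*{Line bundles}
We use adelic $\Q$-line bundles \cite{Zh95}, with heights and intersection numbers divided by the degree of the ground field. Pull back symmetric bundles on $J$ and $J\times J$, with their canonical metrics, along $x\mapsto(2g-2)x-\omega$. This gives bundles $L^u$ on $Y$ and $P_t$ on $Y\times Y$ with heights
$$h_{L^u}(x)=\langle x,ux\rangle,\qquad h_{P_t}(x,y)=\langle x,ty\rangle,$$
for $t$ and $u=u^*$ in $\End(J)\otimes\Q$. The degree of $L^u$ is $2\tr u$. Put $L=L^1/2g$, and let $L_1,L_2$ be its two pullbacks to $Y\times Y$. A bundle coming in this way from a positive definite quadratic form is nef, and its underlying bundle is ample.

Let $F_1,F_2$ be the numerical classes of the fibres of the two projections. A divisor $Z$ on $Y\times Y$ has degrees $d_i=Z\cdot F_i$ and induces an endomorphism $\gamma_Z$ of $J$. We have the classical formulas
\begin{equation}\label{eq:corr}
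\begin{gathered}
Z\cdot Z'=d_1d_2'+d_2d_1'-2\tr(\gamma_Z^*\gamma_{Z'}),\\
P_t\cdot Z=2\tr(t\gamma_Z),\qquad P_t^2=-2\tr(t^*t).
\end{gathered}
\end{equation}
If $Z$ is effective, then $\|\gamma_Z\|\le\sqrt{d_1d_2}$ by the Cauchy--Schwarz inequality for differentials on its components.

\subsection*{Admissible metrics}
The following facts are in \cite{Zh93}; see also \cite{Yu21}. We work over a number field $k$ over which all objects in question are defined and $Y$ has split semistable reduction. Sums over places $v$ carry the weights $[k_v:\Q_v]/[k:\Q]$.

Let $\mu_v$ be the admissible probability measure. Let $G_v$ be its Green function, so that $dd^cG_v(x,\cdot)=\mu_v-[x]$ and $\int G_v(x,\cdot)\mu_v=0$. A metric is admissible if its curvature is a multiple of $\mu_v$. The admissible metric on $\omega$ is given by
$$\log\|dz\|_v(x)=\lim_{x'\to x}\big(G_v(x,x')+\log|z(x')|_v\big),$$
where $z$ is a local parameter at $x$. Let $\omega_a^2\ge0$ be the admissible self-intersection of $\omega$, and put $\nu=\omega_a^2/(4g(g-1))$. Then $L$ is admissible, and
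\begin{gather}
L^2=\nu,\qquad h_\omega(x)=\tfrac{g-1}{g}\|x\|^2+\nu,\label{eq:adj}\\
\sum_vG_v(x,y)=\frac{\|x\|^2+\|y\|^2}{2g}-\langle x,y\rangle-\nu\qquad(x\ne y).\label{eq:mum}
\end{gather}

For archimedean $v$ put $\delta_v=\sup(-G_v)>0$. For finite $v$ let $\delta_v$ be the total length of the reduction graph, scaled by $\log|\cdot|_v$. At such a place $G_v$ is the local intersection number plus the Green function of the graph. The latter has absolute value at most $\delta_v$, by its expression in terms of resistances. So $G_v\ge-\delta_v$ for all $v$. We put
$$B=B(Y)=\omega_a^2+\sum_v\delta_v .$$

Wilms \cite{Wil} proved that Faltings' invariant satisfies $\delta_F>-2g\log2\pi^4$ and $\sup(-G_v)<\frac{\max(6,g+1)}{24g}\delta_F+\frac34g\log g+4$. Also, $\omega_a^2$ is at most the Arakelov self-intersection of $\omega$. The arithmetic Noether formula therefore gives
\begin{equation}\label{eq:B}
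B\ll\max(h_F(Y),\,g\log g).
\end{equation}

\subsection*{Small points and small sections}
For a nonzero section $s$ of an adelic line bundle, put $h(s)=\sum_v\log\sup\|s\|_v$. We will use two theorems.

\begin{theorem}[Zhang {\cite[Theorem 1.10]{Zh95}}]\label{thm:zhang}
For each $\varepsilon>0$, infinitely many $x\in Y(\Qbar)$ satisfy $h_L(x)\le\nu+\varepsilon$.
\end{theorem}

\begin{theorem}[Yuan {\cite[Theorem 2.2]{Yu08}}]\label{thm:yuan}
Let $M,M'$ be nef adelic $\Q$-line bundles on $Y\times Y$ with ample underlying bundles, and let $\varepsilon>0$. For all large and sufficiently divisible $n$, the space $H^0(n(M-M'))$ has a basis $(s_i)$ with
$$\sum_ih(s_i)\le-\frac{n^3}{6}\big(M^3-3M^2M'-\varepsilon\big).$$
\end{theorem}

Yuan states this as a lower bound for $\chi_{\sup}$ for ample hermitian bundles. The form above follows by uniform approximation of the metrics and Minkowski's second theorem.

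\section{Vojta's method with endomorphisms}\label{sec:method}

We begin with a Liouville inequality. Expand a section $s$ at $(x,y)$ as $\sum c_{ij}z^iw^j$, using a local frame and local parameters $z$ at $x$ and $w$ at $y$. We call $(i,j)$ a \emph{vertex} if it is a vertex of the Newton polygon. This means that for all $\kappa$ in some open interval of positive numbers, it is the unique pair with $c_{ij}\ne0$ that minimizes $i+\kappa j$.

\begin{lemma}\label{lem:liou}
Let $V=aL_1+bL_2-P_t$ be the pullback of a line bundle on $J\times J$. Let $s\ne0$ be a section of $V$ with a vertex $(i,j)$ at $(x,y)$. Then
$$h(s)+h_V(x,y)+i\|x\|^2+j\|y\|^2\ge-(a+b)B.$$
\end{lemma}

\begin{proof}
The coefficient $c_{ij}$ defines a nonzero element $c$ of $V|_{(x,y)}\otimes\omega|_x^{\otimes i}\otimes\omega|_y^{\otimes j}$, independent of all choices. We will show that $i\le a$, that $j\le b$, and that for every $v$
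\begin{equation}\label{eq:loc}
\log\|c\|_v\le\log\sup\|s\|_v+(a+b)\delta_v .
\end{equation}
The lemma then follows from the product formula and \eqref{eq:adj}.

First let $v$ be archimedean. We drop it from the notation and scale $s$ so that $\sup\|s\|=1$. The metric on $V$ is admissible on every fibre. So for all but finitely many $w\in Y$, the section $s(\cdot,w)$ has $a$ zeros $\zeta_m(w)$, and
\begin{equation}\label{eq:fac}
\log\|s(z,w)\|=u_0(w)-\sum_{m=1}^aG(z,\zeta_m(w)),
\end{equation}
where $u_0(w)=\int\log\|s(\cdot,w)\|\,\mu\le0$.

Choose $\kappa_0<\kappa<\kappa_1$ in the interval attached to the vertex. As $w\to0$, we have $s=c_{ij}z^iw^j(1+o(1))$ uniformly on the annulus $|w|^{1/\kappa_0}\le|z|\le|w|^{1/\kappa_1}$. Hence $s(\cdot,w)$ has no zeros on this annulus and exactly $i$ in the disc it surrounds. In particular $i\le a$. Define
$$u(w)=\max_{\#I=a-i}\Big(u_0(w)-\sum_{m\in I}G(x,\zeta_m(w))\Big)\le a\delta .$$
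For $w$ near $y$, the maximum is attained by the outer zeros. Take $|z|=|w|^{1/\kappa}$. Then $G(z,\zeta_m)$ equals $G(z,x)+o(1)$ for an inner zero and $G(x,\zeta_m)+o(1)$ for an outer one. So \eqref{eq:fac} and the definition of the metric on $\omega$ give
\begin{equation}\label{eq:lim}
\lim_{w\to y}\big(u(w)+jG(y,w)\big)=\log\|c\|.
\end{equation}

Outside a finite set the $\zeta_m$ are locally holomorphic, and each is either identically $x$ or never equal to $x$. There \eqref{eq:fac} gives $dd^cu_0=-b\mu+\sum_m\zeta_m^*\mu$. Hence each finite term in the maximum has $dd^c$ equal to $-b\mu+\sum_{m\notin I}\zeta_m^*\mu\ge-b\mu$. As $u$ is bounded above, it extends over the finite set, and $dd^cu+b\mu$ is a positive measure of mass $b$. By \eqref{eq:lim} this measure is $j[y]+\mu'$ with $\mu'\ge0$. So $j\le b$, and
$$u(w)+jG(y,w)=\int u\,\mu-\int G(w,\cdot)\,\mu'\le(a+b)\delta .$$
This proves \eqref{eq:loc} for archimedean $v$.

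Now let $v$ be finite. The points $x$ and $y$ reduce to smooth points of the minimal regular model. Choose $z$ and $w$ to identify their residue discs with the open unit disc. The product of these discs maps to one component of the N\'eron model of $J\times J$. On each component the canonical metric is a constant multiple of a model metric. So $V$ has a frame $\mathbf e$ of constant norm on the bidisc, and Cauchy's inequality gives $\|c_{ij}\mathbf e\|_v\le\sup\|s\|_v$. Finally, $\log\|dz\|_v(x)$ and $\log\|dw\|_v(y)$ are values of the Green function of the graph, so they are at most $\delta_v$.
\end{proof}

The next theorem is the main inequality. It puts no condition on the ratio $\|x\|/\|y\|$.

\begin{theorem}\label{thm:main}
Let $\alpha,\eta,\lambda$ be positive rational numbers, let $t\in\End(J)\otimes\Q$ satisfy $\|t\|<1$, and put $H=g(\lambda^{-1}L_1+\lambda L_2)$. Suppose that on $Y\times Y$ the class $\alpha H-P_t$ is numerically equivalent to $Q+Z$, where $Q$ is nef and $Z$ is an effective $\Q$-divisor. Let $x,y\in Y(\Qbar)$ satisfy
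$$\min(\|x\|^2,\|y\|^2)>256\,\eta^{-3}gB,\qquad\langle x,ty\rangle\ge(\alpha+3\eta)\,\frac{\lambda^{-1}\|x\|^2+\lambda\|y\|^2}{2}.$$
Then $(x,y)$ lies in the support of $Z$.
\end{theorem}

\begin{proof}
Suppose not. Put $R=\min(\|x\|^2,\|y\|^2)$, $\Lambda=\lambda+\lambda^{-1}$ and
$$S=h_H(x,y)=\tfrac12(\lambda^{-1}\|x\|^2+\lambda\|y\|^2).$$
Then $\Lambda\le2S/R$, and $\alpha+3\eta\le1$ because $\langle x,ty\rangle\le S$. Let $V=(\alpha+\eta)H-P_t$, so that $h_V(x,y)\le-2\eta S$. Take $n$ large and sufficiently divisible. We estimate the heights of a basis of $H^0(nV)$ in two ways.

Call a section \emph{visible} if $c_{ij}\ne0$ for some $(i,j)$ in the triangle $\lambda i+\lambda^{-1}j\le n\eta/4$. A visible section has a vertex in this triangle, and there $i\|x\|^2+j\|y\|^2\le n\eta S/2$. By Lemma \ref{lem:liou},
\begin{equation}\label{eq:vis}
h(s)\ge2n\eta S-n\eta S/2-ng\Lambda B\ge n\eta S .
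\end{equation}

We claim that the coefficients in the triangle can be prescribed freely. The bundle $\frac{n\eta}2H$ is the external product of bundles of degrees at least $n\eta/\lambda$ and $n\eta\lambda$. So the claim holds for its sections, by Riemann--Roch on $Y$. The class $V-Z-\frac\eta2H\equiv Q+\frac\eta2H$ is ample, and $Z$ avoids $(x,y)$. Hence $n(V-\frac\eta2H)$ has a section that does not vanish at $(x,y)$, and multiplying by it proves the claim. The triangle contains at least $n^2\eta^2/32$ pairs $(i,j)$. Therefore every basis of $H^0(nV)$ contains at least $n^2\eta^2/32$ visible sections.

Next, $h_V\le2h_H$ everywhere. By Theorem \ref{thm:zhang}, the points with $h_H\le g\Lambda(\nu+\varepsilon)$ are Zariski dense. Evaluating at one of them shows that every nonzero section has $h(s)\ge-2ng\Lambda\nu$. Filtering by the order of vanishing along a fibre gives $\dim H^0(nV)\le(ng\lambda^{-1}+1)(ng\lambda+1)$. With \eqref{eq:vis}, every basis satisfies
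$$\sum_ih(s_i)\ge n^3\big(\eta^3S/32-2g^3\Lambda\nu-o(1)\big).$$

For the upper bound, write $V=M-(1-\alpha-\eta)H$ with $M=H-P_t$. The adelic bundles $M$, $H$ and $2H-M$ are nef. So $M^3\ge0$, and $M^2H\le4H^3=12g^3\Lambda\nu$. Theorem \ref{thm:yuan} gives a basis with $\sum_ih(s_i)\le n^3(6g^3\Lambda\nu+\varepsilon)$.

Comparing the two bounds gives $\eta^3S/32\le8g^3\Lambda\nu\le16g^3\nu S/R$. As $g^2\nu\le B/2$, we get $R\le256\,\eta^{-3}gB$, a contradiction.
\end{proof}

We now show that a point of large height is spread evenly over the Jacobian.

\begin{lemma}\label{lem:even}
Let $0<\eta\le1$, and let $u\in\End(J)\otimes\R$ be symmetric with $0\le u\le1$. If $\|x\|^2\ge\eta^{-2}gB$, then
$$\Big|\langle x,ux\rangle-\frac{\tr u}{g}\|x\|^2\Big|\le3\eta\|x\|^2 .$$
\end{lemma}

\begin{proof}
It is enough to prove the upper bound, since we can replace $u$ by $1-u$. By continuity we may take $u$ rational with $0<u<1$. Put $d=2\tr u\le2g$. The bundles $L^u$ and $2gL-L^u$ are nef, so $(L^u)^2\ge0$ and $L^u\cdot L\le2g\nu$.

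Let $\varphi_v(x)=\int G_v(x,\cdot)\,c_1(L^u)_v$. Then $\varphi_v\ge-d\delta_v$ and $\int\varphi_v\mu_v=0$. Multiplying the metrics of $L^u$ by $e^{-\varphi_v}$ gives an admissible bundle $L'$ with $L'\cdot L=L^u\cdot L$. The kernels $G_v$ are positive semidefinite, so $L'^2\ge(L^u)^2\ge0$.

Write $L'=dL+C+\beta$, where $\beta$ is a constant and $C$ is admissible of degree $0$ with $C\cdot L=0$. By the Hodge index theorem \cite{Zh93}, $C^2=-\|C\|^2$ and $h_C(x)=-\langle C,x\rangle$. We find $\beta\le(2g-d)\nu$, and then
$$\|C\|^2\le d^2\nu+2d\beta\le4g^2\nu\le2B .$$
Therefore
$$\langle x,ux\rangle\le h_{L'}(x)+d\sum_v\delta_v\le\frac{d}{2g}\|x\|^2+\sqrt{2B}\,\|x\|+2gB .$$
The last two terms add up to at most $3\eta\|x\|^2$.
\end{proof}

The following consequence will let us pass from $\|x\|^2$ to the height of the $j$-invariant. Call a point $z$ \emph{small} if $\|z\|^2\le169gB$.

\begin{corollary}\label{cor:compare}
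\textup{(a)} A fixed point of a nontrivial automorphism of $Y$ is small.

\textup{(b)} Let $U$ be a function of degree $n$ on $Y$ whose zeros and poles are small, and whose polar divisor equals $n\xi$ in $\operatorname{Pic}(Y)\otimes\Q$. Let $x,z$ be neither zeros nor poles, with $z$ small. Then
$$h\big(U(x)/U(z)\big)\le\frac{n}{2g}\|x\|^2+256\,nB .$$
\end{corollary}

\begin{proof}
(a) Let $u$ be the orthogonal projector that kills the invariants of the automorphism. It kills the fixed point, and $\tr u\ge(g-1)/2\ge g/4$ by the Hurwitz formula. Now use Lemma \ref{lem:even} with $\eta=1/13$.

(b) Write $\operatorname{div}U=D_0-D_\infty$. The function $\log|U|_v-G_v(D_\infty-D_0,\cdot)$ is constant. Hence
$$\log|U(x)/U(z)|_v\le G_v(D_\infty,x)+G_v(D_0,z)+2n\delta_v ,$$
and the right side is nonnegative. Sum over $v$ using \eqref{eq:mum}. The pairings cancel because $D_0$ and $D_\infty$ have class $n\xi$.
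\end{proof}

Now let $X/K$ be a curve of genus $g_X$ with an RM factor $A$ of dimension $r\ge2$. Then $\T=\End_K(A)\otimes\Q$ is a direct factor of $\End_K(J_X)\otimes\Q$. The algebra $\T\otimes\R$ has a basis of orthogonal symmetric idempotents $e_1,\dots,e_r$ of trace $1$. Let $f_i$ be a differential on $X$ spanning the image of $e_i$.

It will be convenient to measure heights on a cover. Let $\rho:Y\to X$ be a finite map over $\Qbar$. For $t\in\T\otimes\R$ put $\tilde t=(\deg\rho)^{-1}\rho^*t\rho_*$. The map $t\mapsto\tilde t$ preserves products, adjoints and traces.

\begin{proposition}\label{prop:corr}
Let $1\le m\le r$ be an integer. Let $x,y\in Y(\Qbar)$ be such that $\tilde e_ix$ and $\tilde e_iy$ are linearly dependent for each $i$, and suppose that
$$\min(\|x\|^2,\|y\|^2)\ge10^{14}\Big(\frac{g\,g_X^3}{m\,r^3}\Big)^3gB(Y).$$
Then $(\rho(x),\rho(y))$ lies on a reduced curve $D\subset X\times X$ that is defined over $K$, contains no fibre, and has degrees $d_1,d_2\le4g_X/r$. For all but at most $m/2$ indices $i$, we have on its normalization
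\begin{equation}\label{eq:sq}
d_1\operatorname{pr}_2^*f_i^2=d_2\operatorname{pr}_1^*f_i^2 .
\end{equation}
If $m=1$, then moreover $d_1,d_2\le(g_X-1)/(r-1)$.
\end{proposition}

\begin{proof}
Put
$$\eta=\frac{mr^3}{5760\,g\,g_X^3},\qquad\theta=10\eta g\le\frac r8,\qquad\varepsilon=\frac{9g_X\theta}{r^2}=\frac{mr}{64g_X^2}.$$
Both heights exceed $256\,\eta^{-3}gB$.

\emph{Step 1: the endomorphism.} Put $a_i=\|\tilde e_ix\|^2/\|x\|^2$ and $b_i=\|\tilde e_iy\|^2/\|y\|^2$. Apply Lemma \ref{lem:even} to the sum of the $\tilde e_i$ with $a_i<1/g$. This gives $\sum_i\max(0,1/g-a_i)\le3\eta$, and the same holds for the $b_i$. So
$$\sum_i\sqrt{a_ib_i}\ge\sum_i\min(a_i,b_i)\ge r/g-6\eta .$$
By linear dependence, for suitable signs we have $\sum_i\pm\langle x,\tilde e_iy\rangle=\|x\|\|y\|\sum_i\sqrt{a_ib_i}$. Choose $t=\sum t_ie_i\in\T$ with the $t_i$ close to these signs and $|t_i|<1$. Choose a rational $\lambda$ close to $\|x\|/\|y\|$. Then the inequalities in Theorem \ref{thm:main} hold for $\tilde t$, with $\alpha=r/g-10\eta=(r-\theta)/g$.

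\emph{Step 2: the curve.} On $X\times X$ put $F=\lambda^{-1}F_1+\lambda F_2$ and $W=(r-\theta)F-P_t$. We have $(r-\theta)^2-r\ge r^2/4$. So $W^2>0$ and $W\cdot F>0$, and $W$ is big. Let $W=Q+Z$ be its Zariski decomposition. The pullback of $W$ to $Y\times Y$ is numerically $(\deg\rho)(\alpha H-P_{\tilde t})$. By Theorem \ref{thm:main}, the point $(\rho(x),\rho(y))$ lies on a component $C$ of $Z$.

Put $\phi=F\cdot Z$. Then $\|\gamma_Z\|\le\sqrt{d_1(Z)d_2(Z)}\le\phi/2$, so $P_t\cdot Z\le r\phi$ and
$$0>Z^2=W\cdot Z\ge-\theta\phi .$$
Also $(r-\theta)^2\phi^2\le(P_t\cdot Z)^2\le4r\tr(\gamma_Z^*\gamma_Z)$. By \eqref{eq:corr},
$$Z^2\le\frac{\phi^2}2-\frac{(r-\theta)^2\phi^2}{2r}\le-\frac{r\phi^2}8 .$$
Hence $\phi\le8\theta/r$. Since $Q\cdot C=0$, formula \eqref{eq:corr} now gives
$$W\cdot C=Z\cdot C\le(1+g_X/2)\,\phi\,(F\cdot C)\le(8g_X\theta/r)\,(F\cdot C).$$
Therefore $P_t\cdot C\ge(1-\varepsilon)r\,(F\cdot C)$. In particular $C$ is not a fibre. The same inequality holds for the union $D$ of the conjugates of $C$ over $K$.

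\emph{Step 3: the degrees.} The endomorphism $\gamma_D$ is defined over $K$. Let $\sum\gamma_ie_i$ be its component in $\T$. By Step 2, $\sum t_i\gamma_i\ge(1-\varepsilon)r\sqrt{d_1d_2}$. So
\begin{equation}\label{eq:low}
\sum_i\gamma_i^2\ge(1-2\varepsilon)\,r\,d_1d_2 .
\end{equation}
The adjunction formula for $D$ and the Hurwitz formula for its components give $D^2+(2g_X-2)(d_1+d_2)\ge(2g_X-2)\max(d_1,d_2)$. By \eqref{eq:corr}, this implies
\begin{equation}\label{eq:up}
\sum_i\gamma_i^2\le\tr(\gamma_D^*\gamma_D)\le d_1d_2+(g_X-1)\min(d_1,d_2).
\end{equation}
As $(1-2\varepsilon)r-1\ge r/4$, we get $\max(d_1,d_2)\le4g_X/r$.

\emph{Step 4: integrality.} The element $\sum(d_1d_2-\gamma_i^2)e_i$ of $\T$ is integral over $\Z$ and totally nonnegative. By \eqref{eq:low} its trace is at most $2\varepsilon r(4g_X/r)^2=m/2$. A totally positive algebraic integer in a number field has trace at least the degree of the field. So $\gamma_i^2=d_1d_2$ for all but at most $m/2$ indices.

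Scale $f_i$ to have norm $1$. The two pullbacks of $f_i$ to $D$ have squared norms $d_1,d_2$ and inner product $\gamma_i$. When $\gamma_i^2=d_1d_2$, equality holds in the Cauchy--Schwarz inequality, and this gives \eqref{eq:sq}. If $m=1$, then $\sum\gamma_i^2=rd_1d_2$, and the last assertion follows from \eqref{eq:up}.
\end{proof}

\begin{remark}\label{rem:dep}
Suppose that the class $\rho_*\xi$ is defined over $K$. The hypothesis of linear dependence then holds in two cases.
\begin{enumerate}
\item The factor $A$ has rank at most one and $\rho(x),\rho(y)\in X(K)$. Indeed, each space $e_i(J_X(K)\otimes\R)$ then has dimension at most $1$.
\item The group $A(K)$ is finite and $\rho(x),\rho(y)$ are conjugate quadratic points. Indeed, then $\tilde e_ix+\tilde e_iy=0$.
\end{enumerate}
\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:gen}]
Apply Proposition \ref{prop:corr} with $Y=X$ and $m=1$ to any two of the points in question. Its height condition holds by \eqref{eq:B}. By \eqref{eq:sq}, the function $f_1^2/f_2^2$ takes the same value at both points. This function is nonconstant of degree at most $4g-4$. If $r>(g+1)/2$, then $d_1=d_2=1$, so $D$ is the graph of an automorphism defined over $K$.
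\end{proof}

\section{Results}\label{sec:results}

In this section $X$ is $X_0(p)$, $X_0^*(N)$ with $N$ squarefree, or $\Xns(p)$, and the level is large. Note that $X_0^+(p)=X_0^*(p)$. Table \ref{tab} lists the data with which we will apply Proposition \ref{prop:corr}.

\begin{table}[ht]
\centering
\begin{tabular}{ccccc}
\toprule
$X$ & $Y$ & rank of $A$ & $m$ & height bound\\
\midrule
$X_0(p)$ & $X_0(11p)$ & zero & $r$ & $p^2\log p$\\
$X_0^+(p)$ & $X_0(11p)$ & one & $r$ & $p^2\log p$\\
$X_0^*(N)$ & $X(N)$ & one & $1$ & $N^{57}$\\
$\Xns(p)$ & $X(p)$ & one & $1$ & $p^{57}$\\
\bottomrule
\end{tabular}
\medskip
\caption{The four applications of Proposition \ref{prop:corr}}\label{tab}
\end{table}

\subsection{The RM factors}
In each case $J_X$ is isogenous over $\Q$ to a product of abelian varieties $A_f$ attached to distinct Galois orbits of newforms of weight $2$.
\begin{itemize}
\item For $X_0(p)$ these are all the newforms of level $p$.
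\item For $X_0^*(N)$ they are the newforms of level dividing $N$ that are fixed by all their Atkin--Lehner involutions.
\item For $\Xns(p)$ they are the newforms of level $p^2$ fixed by $w_{p^2}$ \cite{Chen}.
\end{itemize}
The $A_f$ are pairwise non-isogenous, and $\End_\Q(A_f)\otimes\Q$ is the totally real coefficient field of $f$ \cite{Rib}. So every subproduct is an RM factor, and $\End_\Q(J_X)$ is commutative.

If $L(f,s)$ vanishes to order $0$ or $1$ at $s=1$, then $\rk A_f(\Q)$ is $0$ or $\dim A_f$, respectively. This is the theorem of Gross--Zagier and Kolyvagin--Logachev; see the appendix of \cite{DLF}. Kowalski and Michel \cite{KM1,KM2} proved that for large $p$, each of these two orders occurs for $\gg p$ newforms of level $p$. We also need a weaker bound that is effective and covers level $p^2$. It follows from the first moment studied in \cite{DLF}.

\begin{lemma}\label{lem:nonvan}
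Let $N=p$ or $p^2$, with $p$ larger than an effective constant. Then $\gg N^{1/4}/\log N$ newforms of level $N$ are fixed by $w_N$ and have $L'(f,1)\ne0$.
\end{lemma}

\begin{proof}
The forms fixed by $w_N$ have an orthogonal basis consisting of newforms and, if $N=p^2$, of the forms $f_0+f_0|w_N$ with $f_0$ new of level $p$. Write $(f,f)$ for the Petersson norm. The Petersson formula for this space \cite[\S5]{DLF}, with Weil's bound and $|J_1(x)|\le x/2$, gives
$$\sum_f\frac{a_n(f)}{(f,f)}=2\pi\,\mathbf 1_{n=1}+O(n/N).$$
We have $L'(f,1)=2\sum_na_nn^{-1}E_1(2\pi n/\sqrt N)$, where $E_1$ is the exponential integral. It follows that
$$\sum_f\frac{L'(f,1)}{(f,f)}\gg\log N,\qquad|L'(f,1)|\ll N^{1/4}\log N .$$

An old basis element has norm $2(p-1)(f_0,f_0)$ \cite[\S5]{DLF}, and $\sum(f_0,f_0)^{-1}\ll1$ by the Petersson formula at level $p$. So the old forms contribute $O(p^{-1/2}\log p)$. For a newform, integrating over the embedded cusp neighbourhood $\operatorname{Im}\tau>1/N$ gives $(f,f)\gg\sum_{n\le N}a_n^2/n$. This is $\gg\sqrt N/\log N$, because $a_\ell^2-a_{\ell^2}=\ell$ for every prime $\ell<\sqrt N$. So each newform contributes $O(N^{-1/4}\log^2N)$, and the lemma follows.
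\end{proof}

\subsection{Correspondences of small degree}
We now identify the curve $D$. The first step of the proof adapts an argument used for automorphisms by Kenku and Momose \cite{KeMo}. The last step is a case of Helling's description of maximal groups \cite{Hel}.

\begin{proposition}\label{prop:rigid}
Let $\ell$ be a prime not dividing the level of $X$, and suppose that $r>160(\ell+1)$. Let $D$ be as in Proposition \ref{prop:corr}, with $K=\Q$. Then every component of $D$ is the diagonal or, if $X=X_0(p)$, the graph of $w_p$.
\end{proposition}

\begin{proof}
By Abramovich \cite{Abr}, a congruence modular curve of genus $g'$ has gonality at least $\frac{21}{200}(g'-1)$. By the Hurwitz formula, the same holds for its quotients. So $X$ has gonality at least $g_X/20$, which exceeds $2(\ell+1)d_1$.

The correspondences $D$ and $T_\ell$ commute on $J_X$. Hence for all $z,z'\in X$,
$$DT_\ell(z)+T_\ell D(z')\sim T_\ell D(z)+DT_\ell(z').$$
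These divisors have degree $2(\ell+1)d_1$, so they are equal. Taking $z'$ general gives $DT_\ell(z)=T_\ell D(z)$ for all $z$. In particular, the image under $D$ of the set of cusps is a finite set stable under $T_\ell$. A non-cuspidal point has infinite orbit under $T_\ell$, so $D$ sends cusps to cusps.

Near each cusp use the coordinate $\tau\mapsto\sigma\tau$, for a fixed $\sigma\in\operatorname{SL}_2(\Z)$ taking $\infty$ to that cusp. For the unique cusp of $X_0^*(N)$ take $\sigma=1$. The branches of $T_\ell$ have the form $\tau\mapsto\ell^{\pm1}\tau+b$. Both slopes occur starting from each cusp. Since $T_\ell$ is symmetric, both also occur ending at each cusp. By Puiseux's theorem, the branches of $D$ have the form
$$\tau\mapsto a\tau+b+\sum_{\kappa>0}b_\kappa e^{2\pi i\kappa\tau},\qquad a\in\Q_{>0}.$$
If a branch is not affine, call the least $\kappa$ with $b_\kappa\ne0$ its order. Only finitely many orders occur. Suppose that there is one, and let $\kappa$ be the largest. Then $DT_\ell$ has a branch of order $\ell\kappa$ and $T_\ell D$ has none, a contradiction. So all branches of $D$ are affine.

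At least two indices, say $1$ and $2$, satisfy \eqref{eq:sq}. Consider $\Phi=f_1^2/f_2^2$ as a function on the upper half-plane. A branch of a component of $D$ gives an identity $\Phi(\sigma'(a\tau+b))=\Phi(\sigma\tau)$. The real line is the natural boundary of $\Phi$, so $b$ is real. The component is therefore the image of the graph of some $\beta\in\PSL_2(\R)$ with $\Phi\circ\beta=\Phi$.

Let $\Gamma\subset\PSL_2(\R)$ be the group defining $X$, and let $\Gamma'=\langle\Gamma,\beta\rangle$. The orbits of $\Gamma'$ lie in level sets of $\Phi$, so $\Gamma'$ is discrete. Hence it contains $\Gamma$ with finite index, and it lies in the commensurator $\operatorname{PGL}_2^+(\Q)$. By \eqref{eq:sq}, $\beta$ multiplies $f_1^2$ by a positive number. As the index is finite, $f_1^2$ is invariant under $\Gamma'$.

For each prime $q$, the group $\Gamma'$ has a finite orbit on the Bruhat--Tits tree of $\operatorname{PGL}_2(\Q_q)$. So it fixes a vertex or the midpoint of an edge. The fixed set of $\Gamma$ is
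\begin{itemize}
\item the midpoint of the standard edge, if $X=X_0^*(N)$ and $q\mid N$;
\item the closed standard edge, if $X=X_0(p)$ and $q=p$;
\item the standard vertex in all other cases.
\end{itemize}
For $X_0^*(N)$ this gives $\Gamma'=\Gamma$. For $\Xns(p)$ it gives $\Gamma'\subset\PSL_2(\Z)$. For $X_0(p)$ it shows that $\Gamma'$ lies in $\langle\Gamma,w_p\rangle$, in $\PSL_2(\Z)$, or in the conjugate of $\PSL_2(\Z)$ by $w_p$.

For $p\ge13$, the Borel subgroups and the normalizers of non-split Cartan subgroups are maximal in $\PSL_2(\mathbb F_p)$. Also, $\Gamma'$ is not conjugate to $\PSL_2(\Z)$, since that group has no nonzero cusp form of weight $4$. So $\Gamma'=\Gamma$, or $X=X_0(p)$ and $\Gamma'=\langle\Gamma,w_p\rangle$.
\end{proof}

\subsection{The case $X_0(p)$}

\begin{proof}[Proof of Theorem \ref{thm:quad}]
Let $N=11p$ and $Y=X_0(N)$. This curve has genus $g=p$ and no elliptic points. Ullmo \cite{Ull} proved that $h_F(X_0(N))\ll g\log N$ for squarefree $N$ prime to $6$. So $B(Y)\ll p\log p$ by \eqref{eq:B}.

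We first compare heights on $Y$. As there are no elliptic points, $\xi$ is a rational combination of cusps. By the Manin--Drinfeld theorem, every cusp then has N\'eron--Tate height $0$. The function $U=\Delta(\tau)/\Delta(N\tau)$ has cuspidal divisor and degree at most $12(p+1)$. It takes the value $N^6$ at the fixed point $i/\sqrt N$ of $w_N$. Corollary \ref{cor:compare} gives
$$h(U(x))\ll\|x\|^2+p^2\log p$$
for all non-cuspidal $x$.

Let $x$ correspond to the isogeny $E\to E'$. Suppose that $v$ is finite and $|j(E)|_v>1$, or that $v$ is archimedean and the reduced period ratio of $E$ has imaginary part at least $N$. Then $E$ and $E'$ have Tate parameters $q$ and $q'$, and for some factorization $N=ab$ we have
$$|q'|_v=|q|_v^{a/b},\qquad U(x)=b^{12}\Delta(q)/\Delta(q').$$
Here $|1-a/b|\ge1/2$ once $p\ge23$. At the remaining places $\log^+|j(E)|_v$ is $0$ if $v$ is finite and $O(N)$ otherwise. So at every place
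$$\log^+|j(E)|_v\le2\big|\log|U(x)|_v\big|+24\big|\log|N|_v\big|+O(N)\,\mathbf 1_{v\mid\infty}.$$
Summing gives $h(j(x))\le4h(U(x))+O(N)$, and hence
\begin{equation}\label{eq:jp}
h(j(x))\ll\|x\|^2+p^2\log p .
\end{equation}

Let $X$ be $X_0(p)$ or $X_0^+(p)$. Let $A$ be the product of the $A_f$ with order of vanishing $0$ in the first case and $1$ in the second. Then $r\gg p$ by \cite{KM1,KM2}. So with $m=r$, the height required in Proposition \ref{prop:corr} is $O(p^2\log p)$. The natural map $Y\to X$ is defined over $\Q$, so Remark \ref{rem:dep} applies. Proposition \ref{prop:rigid} applies with $\ell=2$.

Now let $x$ be a quadratic point on $X_0(p)$ of height greater than $cp^2\log p$, with $c$ large, and let $x^\sigma$ be its conjugate. By \eqref{eq:jp}, lifts of $x$ and $x^\sigma$ to $Y$ have the required height. Taking $X=X_0(p)$, we find that $x^\sigma=w_p(x)$. So $x$ lies over a rational point of $X_0^+(p)$. Let $y$ be a second such quadratic point. Taking $X=X_0^+(p)$, we find that $x$ and $y$ have the same image there. Hence $y\in\{x,x^\sigma\}$.
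\end{proof}

\subsection{The cases $X_0^*(N)$ and $\Xns(N)$}

\begin{proof}[Proof of Theorem \ref{thm:rat}]
Let $A$ be the product of the factors $A_f$ of $J_X$ with order of vanishing $1$, and let $\ell$ be the least prime not dividing $N$. For $\Xns(N)$ we have $\ell=2$, and Lemma \ref{lem:nonvan} gives $r\gg N^{1/2}/\log N$.

For $X_0^*(N)$ the lemma gives $r\gg\sum p^{1/4}/\log p$, summed over the primes $p\mid N$ above an effective bound. This sum tends to infinity with $N$. If $\ell$ is large, the sum is also $\gg\ell^{5/4}/\log^2\ell$, since all primes below $\ell$ divide $N$. In both cases, $r>160(\ell+1)$ once $N$ exceeds an effective constant.

Let $Y$ be the connected modular curve $X(N)$. The map $j:Y\to\mathbb P^1$ is a Galois cover branched over $0$, $1728$ and $\infty$. Its degree $n$ satisfies $n\le N^3$ and $g\le n\ll g$. By the Hurwitz formula, the polar divisor of $j$ has class $n\xi$. In particular, $\rho_*\xi$ is defined over $\Q$.

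Javanpeykar \cite[Theorem 1.1.1]{Jav} proved that a cover of $\mathbb P^1$ of degree $n$ with three branch points has $h_F\le13\cdot10^6gn^5$. So $B(Y)\ll n^6$. The points above $0$, $1728$ and $\infty$ are small by Corollary \ref{cor:compare}(a). Part (b), with $U=j$ and $z$ above $1728$, gives
$$h(j(x))\ll\|x\|^2+n^7 .$$

With $m=1$, the height required in Proposition \ref{prop:corr} is $\ll g^{13}B(Y)\ll N^{57}$. Take two points of $X(\Q)$ of height greater than $cN^{57}$, with $c$ large. They have lifts to $Y$ of the required height, and Remark \ref{rem:dep} applies to these lifts. By Propositions \ref{prop:corr} and \ref{prop:rigid}, the two points are equal. All the constants used are effective.
\end{proof}

\begin{remark}\label{rem:last}
By the isogeny theorem of Gaudron and R\'emond \cite{GR}, a non-CM non-cuspidal quadratic point on $X_0(p)$ has height $\gg\sqrt p$ for large $p$. So two things separate Theorem \ref{thm:quad} from Conjecture \ref{conj} at prime level: the range of heights between $\sqrt p$ and $p^2\log p$, and the possible exceptional pair. To remove the exception by our method one would like to take $y$ to be a Heegner point, but the Heegner points of small degree lie below the height required in Theorem \ref{thm:main}.
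\end{remark}

\begin{thebibliography}{99}
\bibitem{Abr} D.~Abramovich, \emph{A linear lower bound on the gonality of modular curves}, Int. Math. Res. Not. (1996).
\bibitem{ADK} N.~Ad\v zaga, M.~Derickx and T.~Keller, \emph{Semi-stable models, local heights and quadratic Chabauty for $X_0(N)^*$}, arXiv:2609.40207.
\bibitem{AKNOV} N.~Ad\v zaga, T.~Keller, P.~Michaud-Jacobs, F.~Najman, E.~\"Ozman and B.~Vukorepa, \emph{Computing quadratic points on modular curves $X_0(N)$}, Math. Comp. 93 (2024).
\bibitem{BDMTV} J.~Balakrishnan, N.~Dogra, J.~S.~M\"uller, J.~Tuitman and J.~Vonk, \emph{Explicit Chabauty--Kim for the split Cartan modular curve of level 13}, Ann. of Math. 189 (2019).
\bibitem{BPR} Yu.~Bilu, P.~Parent and M.~Rebolledo, \emph{Rational points on $X_0^+(p^r)$}, Ann. Inst. Fourier 63 (2013).
\bibitem{Chen} I.~Chen, \emph{The Jacobians of non-split Cartan modular curves}, Proc. London Math. Soc. 77 (1998).
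\bibitem{DLF} N.~Dogra and S.~Le Fourn, \emph{Quadratic Chabauty for modular curves and modular forms of rank one}, Math. Ann. 380 (2021); arXiv:1906.08751.
\bibitem{Elk} N.~Elkies, \emph{On elliptic $K$-curves}, in Modular curves and abelian varieties, Progr. Math. 224 (2004).
\bibitem{FW} G.~Faltings and G.~W\"ustholz, \emph{Diophantine approximations on projective spaces}, Invent. Math. 116 (1994).
\bibitem{GFP} N.~Garcia-Fritz and H.~Pasten, \emph{Effective Mordell for curves with enough automorphisms}, arXiv:2503.10443.
\bibitem{GR} \'E.~Gaudron and G.~R\'emond, \emph{Th\'eor\`eme des p\'eriodes et degr\'es minimaux d'isog\'enies}, Comment. Math. Helv. 89 (2014).
\bibitem{Hel} H.~Helling, \emph{Bestimmung der Kommensurabilit\"atsklasse der Hilbertschen Modulgruppe}, Math. Z. 92 (1966).
\bibitem{Jav} A.~Javanpeykar, \emph{Polynomial bounds for Arakelov invariants of Belyi curves}, Algebra Number Theory 8 (2014).
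\bibitem{KeMo} M.~A.~Kenku and F.~Momose, \emph{Automorphism groups of the modular curves $X_0(N)$}, Compositio Math. 65 (1988).
\bibitem{KM1} E.~Kowalski and P.~Michel, \emph{The analytic rank of $J_0(q)$ and zeros of automorphic $L$-functions}, Duke Math. J. 100 (1999).
\bibitem{KM2} E.~Kowalski and P.~Michel, \emph{A lower bound for the rank of $J_0(q)$}, Acta Arith. 94 (2000).
\bibitem{Man} Yu.~I.~Manin, \emph{The $p$-torsion of elliptic curves is uniformly bounded}, Izv. Akad. Nauk SSSR Ser. Mat. 33 (1969).
\bibitem{Maz} B.~Mazur, \emph{Rational isogenies of prime degree}, Invent. Math. 44 (1978).
\bibitem{MR} D.~McKinnon and M.~Roth, \emph{Seshadri constants, diophantine approximation, and Roth's theorem for arbitrary varieties}, Invent. Math. 200 (2015).
\bibitem{NN} F.~Najman and I.~Novak, \emph{Quadratic points on modular curves $X_0(N)$ for $N\le100$}, Res. Number Theory 12 (2026), Article 23; the arXiv version adds $N=93$.
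\bibitem{Par} P.~Parent, \emph{Heights on squares of modular curves}, with an appendix by P.~Autissier, Algebra Number Theory 12 (2018).
\bibitem{Rem} G.~R\'emond, \emph{In\'egalit\'e de Vojta g\'en\'eralis\'ee}, Bull. Soc. Math. France 133 (2005).
\bibitem{Rib} K.~Ribet, \emph{Twists of modular forms and endomorphisms of abelian varieties}, Math. Ann. 253 (1980).
\bibitem{Ull} E.~Ullmo, \emph{Hauteur de Faltings de quotients de $J_0(N)$, discriminants d'alg\`ebres de Hecke et congruences entre formes modulaires}, Amer. J. Math. 122 (2000).
\bibitem{Voj89} P.~Vojta, \emph{Mordell's conjecture over function fields}, Invent. Math. 98 (1989).
\bibitem{Voj91} P.~Vojta, \emph{Siegel's theorem in the compact case}, Ann. of Math. 133 (1991).
\bibitem{Wil} R.~Wilms, \emph{New explicit formulas for Faltings' delta-invariant}, Invent. Math. 209 (2017).
\bibitem{YYZ} J.~Yu, X.~Yuan and S.~Zhou, \emph{Quantitativity on the number of rational points in the Mordell conjecture}, preprint (2026).
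\bibitem{Yu08} X.~Yuan, \emph{Big line bundles over arithmetic varieties}, Invent. Math. 173 (2008).
\bibitem{Yu21} X.~Yuan, \emph{Arithmetic bigness and a uniform Bogomolov-type result}, arXiv:2108.05625.
\bibitem{Zh93} S.~Zhang, \emph{Admissible pairing on a curve}, Invent. Math. 112 (1993).
\bibitem{Zh95} S.~Zhang, \emph{Small points and adelic metrics}, J. Algebraic Geom. 4 (1995).
\end{thebibliography}

\end{document}
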